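\documentclass{amsart}
\usepackage{amssymb}
\usepackage{a4wide}
\newcommand{\Ps}{\mathbf{P}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Zh}{\widehat{\mathbf{Z}}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\Hy}{\mathbf{H}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\ra}{\rightarrow}
\renewcommand{\phi}{\varphi}
\newtheorem{Lem}{Lemma}[section]
\newtheorem{Prop}[Lem]{Proposition}
\newtheorem{Thm}[Lem]{Theorem}
\newtheorem{Cor}[Lem]{Corollary}
\newtheorem{Ass}[Lem]{Assumption}
\theoremstyle{definition}
\newtheorem{Def}[Lem]{Definition}
\newtheorem{Not}[Lem]{Notation}
\newtheorem{Rem}[Lem]{Remark}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\sgn}{sgn}
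\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}

\begin{document}
\title[Fibrations and homology]{Elliptic fibrations and the homology of automorphism groups of $K3$ surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
For every complex projective $K3$ surface of Picard number $\rho\geq 4k+5$ we prove that the $k$-th rational homology group of the automorphism group is spanned by the Mordell-Weil groups of the elliptic fibrations. Under a condition on the discriminant group we identify the $k$-th homology group of the symplectic automorphism group with a space of Siegel cusp forms of genus $k$ and weight $\rho/2$. In particular we determine the rank of its abelianization whenever $\rho\geq 14$.
\end{abstract}
\maketitle

\section{Introduction}
In this article we relate the elliptic fibrations on a complex projective $K3$ surface $X$ to the homology of its automorphism group. Write $\rho$ for the Picard number of $X$, and $G\subset\Aut(X)$ for the group of symplectic automorphisms, which has finite index. For an elliptic fibration $\pi:X\ra\Ps^1$, with or without a section, the Mordell-Weil group $MW(\pi)$ of its Jacobian acts on $X$ by translations and is an abelian subgroup of $G$.

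Elliptic fibrations have mostly been classified one family of surfaces at a time, for instance by Oguiso \cite{Og} on Kummer surfaces of products and by Kloosterman \cite{Kl} on double planes branched along six lines. Their Mordell-Weil groups are a main source of automorphisms. We ask what these groups generate together, and which relations hold between them. We answer both questions in rational homology of low degree, without listing the fibrations. Our strategy is to regard the fibrations as the cusps of a hyperbolic orbifold, and to test homology classes against theta series.

The results are the following. Throughout, $k$ is a positive integer.

\begin{Thm}\label{thmspan} Let $X$ be a complex projective $K3$ surface with $\rho\geq 4k+5$. Then the natural map
\[ \bigoplus_{\pi} {\textstyle\bigwedge^k} MW(\pi)\otimes\Q \ra H_k(G,\Q), \]
where $\pi$ runs over the elliptic fibrations on $X$, is surjective. The same holds with $\Aut(X)$ in place of $G$. In particular, if $\rho\geq 9$ then the translations generate a subgroup of finite index in $G^{ab}$.
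\end{Thm}

Let $L$ be the lattice $NS(X)$ with the sign of the form reversed. Let $A=L^\vee/L$ be its discriminant form and $\ell$ the minimal number of generators of $A$. Denote by $S^{(k)}_{\rho/2}(A)$ the space of $\C[A^k]$-valued Siegel cusp forms of genus $k$ and weight $\rho/2$ for the Weil representation.

\begin{Thm}\label{thmiso} Suppose that $\rho\geq 4k+5$ and $\rho\geq \ell+2k+3$. Then there is a natural isomorphism
\[ \vartheta: H_k(G,\C)\ra S^{(k)}_{\rho/2}(A). \]
Moreover, the Jacobian fibrations suffice in Theorem~\ref{thmspan}.
\end{Thm}

Since $\ell\leq 22-\rho$, the theorem applies with $k=1$ to every $X$ with $\rho\geq14$, with $k=2$ to every $X$ with $\rho\geq 15$, and with $k=3$ to every $X$ with $\rho\geq 17$.

For $k=1$ the map $\vartheta$ counts walls. If $h$ is an ample class and the $e_\mu$ form the standard basis of $\C[A]$, then
\begin{equation}\label{walls}
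\vartheta(g)=\frac12\sum_{x\in NS(X)^\vee}\bigl(\sgn(x\cdot gh)-\sgn(x\cdot h)\bigr)\,q^{-x^2/2}\,e_x .
\end{equation}
Let $t_P$ be the translation by a section $P$ of a Jacobian fibration, and let $W$ be the orthogonal complement of the fiber and the zero section. Then
\begin{equation}\label{transl}
\vartheta(t_P)=\sum_{y\in W^\vee}(y\cdot P)\,q^{-y^2/2}\,e_y .
\end{equation}
So, up to torsion, the relations in $G^{ab}$ between translations of different fibrations are exactly the linear relations between the theta series (\ref{transl}).

\begin{Cor}\label{corrank} Suppose that $\rho\geq 14$. Then $\Aut(X)^{ab}$ is finite, while
\[ \rank G^{ab}=\Bigl(\frac{\rho-2}{48}+o(1)\Bigr)|A| \qquad\mbox{as } |A|\ra\infty. \]
If $\rho=20$ and $|A|=p>3$ is prime, then $\rank G^{ab}$ is the integer nearest to $3(p-1)/8+h(-p)/2$, where $h(-p)$ is the class number of $\Q(\sqrt{-p})$.
\end{Cor}

Some values are listed in Table~\ref{tabrank}. Theorem~\ref{thmspan} is deduced from a statement on hyperbolic orbifolds.

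\begin{table}
\[\begin{array}{c|cccccccc}
|A| & 3&7&11&19&23&31&43&47\\ \hline
\rank G^{ab} & 1&3&4&7&10&13&16&20
\end{array}\]
\caption{$K3$ surfaces with $\rho=20$ and prime discriminant}\label{tabrank}
\end{table}

\begin{Thm}\label{thmcusp} Let $V$ be a rational quadratic space of signature $(n,1)$ with $n\geq 4k+4$, and let $\Gamma\subset O^+(V)$ be a congruence subgroup. Then $H_k(\Gamma,\Q)$ is spanned by the homology of the unipotent subgroups of $\Gamma$.
\end{Thm}

\begin{Rem} These results concern rational homology only. We do not claim that the translations generate a subgroup of finite index in $G$ itself. The bound $4k+5$ comes from the convergence of an Euler product and we do not claim that it is optimal. Some bound is needed, since Theorem~\ref{thmcusp} fails for a modular curve of positive genus.
\end{Rem}

The group $\Aut(X)$ is finitely generated by Sterk \cite{St}. Generators are known for individual surfaces and families, see for example \cite{Vi} and, with the help of Mordell-Weil groups, \cite{Sh}. Fujiwara, Oguiso and Yu \cite{FOY} use Mordell-Weil groups to study its large scale geometry. We know of no earlier general formula for its Betti numbers, and we have not found Theorem~\ref{thmcusp} in the literature.

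The proofs rest on three deep results: the modularity theorem of Kudla and Millson \cite{KM}, the theorem of Bergeron, Li, Millson and Moeglin that special cycles span the cohomology in low degree \cite{BLMM}, and Howe duality \cite{Wa,GT}. Several ideas are borrowed as well. That the boundary values of a theta lift form the previous lift in the Witt tower is due to Rallis \cite{Ra}, see also \cite{Mo}. Proposition~\ref{nonvan} is a non-vanishing result of the kind proved by Li \cite{Li}; we prove it with the unfolding of \cite{PSR}. For $k=1$ and even $\rho$, Proposition~\ref{basis} is contained in M\"uller's solution of the basis problem \cite{Mu}. It is closely related to injectivity theorems for the Kudla-Millson lift, for which see \cite{LZZ}. Series of the shape (\ref{walls}) were studied in \cite{GZ,Zw}.

Section~\ref{sdef} fixes notation. In Section~\ref{saut} we pass from automorphisms and fibrations to an arithmetic group and its cusps. Section~\ref{scyc} recalls what we need on special cycles and computes their restriction to a cusp. In Section~\ref{stheta} we show that theta series detect all cusp forms. Theorems~\ref{thmcusp} and~\ref{thmspan} are proved in Section~\ref{sI}, Theorem~\ref{thmiso} in Section~\ref{sII}, and Corollary~\ref{corrank} in Section~\ref{srank}.

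\section{Definitions and notation}\label{sdef}
Let $V$ be a rational quadratic space of signature $(\rho-1,1)$ with $\rho\geq 4k+5$, and with bilinear form $(\;,\;)$. In the application $V=L\otimes\Q$. For $x\in V^k$ let $Q(x)$ be the matrix with entries $\frac12(x_i,x_j)$. For a $k\times k$ matrix $D$ put $T[D]=D^tTD$, so that $Q(xD)=Q(x)[D]$.

Let $\widetilde{\Hy}=\{h\in V\otimes\R : (h,h)=-1\}$. Let $\Hy$ be one of its two sheets and $O^+(V)$ the stabilizer of $\Hy$. A \emph{congruence subgroup} of $O^+(V)$ is an arithmetic subgroup containing a principal congruence subgroup.

We write $\A_f$ for the finite adeles, $V_p=V\otimes\Q_p$ and $V_f=V\otimes\A_f$, and we write $O(V_f)$ for the adelic orthogonal group. The kernel of the spinor norm on $SO$ is denoted by $O'$. For an indefinite space of dimension at least three, $O'(V)$ is dense in $O'(V_f)$ by strong approximation \cite[104:4]{OM}.

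\begin{Def} A \emph{cusp} is an isotropic vector $F\in V$ with $(F,h)<0$ for $h\in\Hy$. Choose an isotropic $F'$ with $(F,F')\neq0$, and let $V_0$ be the orthogonal complement of $F$ and $F'$. It is positive definite of dimension $r=\rho-2$. For $\lambda\in V_0$ put
\[ E_\lambda(v)=v+(v,F)\lambda-(v,\lambda)F-\tfrac12(\lambda,\lambda)(v,F)F. \]
These isometries form the unipotent group $N_F\cong V_0$.
\end{Def}

If $\Gamma$ is a congruence subgroup, then $\Gamma\cap N_F$ is a lattice in $V_0$, and so $H_k(\Gamma\cap N_F,\Q)=\bigwedge^kV_0$.

\begin{Not} Let $Mp_f$ be the metaplectic double cover of $Sp_{2k}(\A_f)$, and let $K'$ be the inverse image of $Sp_{2k}(\Zh)$. Let $\cP$ be the Siegel parabolic. For $a\in GL_k(\A_f)$ let $m(a)\in Mp_f$ be a lift of the corresponding element of the Levi factor of $\cP$.

The Schwartz space $\cS(V_f^k)$ carries the action $(g\phi)(x)=\phi(g^{-1}x)$ of $O(V_f)$ and the commuting Weil representation $\omega$ of $Mp_f$. The same holds for $V_0$. There we have
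\[ (\omega(m(a))\phi)(y)=\chi(m(a))\,|\det a|^{r/2}\phi(ya), \]
where $\chi$ is a unitary character.

Let $\cM$ be the space of holomorphic Siegel cusp forms of genus $k$ and weight $\rho/2$, of all congruence levels. We write $f=\sum_{T>0}c(f,T)q^T$ with $q^T=e^{2\pi i\tr T\tau}$. Viewed as a space of automorphic forms, $\cM$ is an admissible representation of $Mp_f$, unitary for the Petersson product $\langle\;,\;\rangle$. Hence it is semisimple. Since cusp forms are bounded on the adelic group, we have for fixed $f$
\begin{equation}\label{hecke} |c(gf,T)|\leq C_f\,(\det T)^{\rho/4}\qquad\mbox{for all } g\in Mp_f \mbox{ and all } T. \end{equation}
\end{Not}

\begin{Def} Let $L$ be an even lattice in $V$ with discriminant form $A$. For $\mu\in A^k$ let $\phi^L_\mu$ be the characteristic function of $\mu+(L\otimes\Zh)^k$. These functions are an orthonormal basis of a unitary representation of $K'$, the Weil representation of $A$. The space $S^{(k)}_{\rho/2}(A)$ consists of the families $f=(f_\mu)$ in $\cM$ for which $\phi^L_\mu\mapsto f_\mu$ commutes with $K'$. An even lattice in $V_0$ with discriminant form $A$ defines the same representation.
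\end{Def}

For $\phi\in\cS(V_{0,f}^k)$ and $\lambda\in V_0^k$ we have the theta series with harmonic coefficients
\[ \theta(\phi,\lambda)=\sum_{y\in V_0^k}\phi(y)\det\bigl((y_i,\lambda_j)\bigr)q^{Q(y)}. \]
It has weight $r/2+1=\rho/2$ and lies in $\cM$.

\section{Automorphisms of $K3$ surfaces}\label{saut}
In this section $V=L\otimes\Q$, and $\Hy$ is the sheet meeting the ample cone. Let $\Gamma_X\subset O^+(V)$ be the group of isometries of $L$ that preserve $\Hy$ and act trivially on $A$. It is a congruence subgroup. Let $R\subset \Gamma_X$ be the group generated by the reflections in $(-2)$-classes. The nef classes form a strict fundamental domain $\Delta\subset\Hy$ for $R$, and the Torelli theorem gives $\Gamma_X=R\rtimes G$, see \cite[Chapters 8 and 15]{Hu}.

\begin{Lem}\label{same} The inclusion $G\ra\Gamma_X$ and the projection $\Gamma_X\ra G$ induce mutually inverse isomorphisms on rational homology. \end{Lem}
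\begin{proof} The groups $G$ and $\Gamma_X$ act properly discontinuously on the contractible spaces $\Delta$ and $\Hy$. So their rational homology is that of $G\backslash\Delta$ and $\Gamma_X\backslash\Hy$ respectively. The inclusion induces a homeomorphism of these quotients. The projection is a left inverse of the inclusion.
\end{proof}

\begin{Lem}\label{cuspmw} For every cusp $F$ there is an elliptic fibration $\pi$ such that the image of $H_k(\Gamma_X\cap N_F,\Q)$ in $H_k(G,\Q)$ is contained in the image of $\bigwedge^kMW(\pi)\otimes\Q$. If $F\in L$ and $(F,L)=\Z$, then $\pi$ is Jacobian. \end{Lem}
\begin{proof} Conjugation acts trivially on homology. After scaling $F$ and applying an element of $R$ we may therefore assume that $F$ is primitive and nef. It is then the fiber class of an elliptic fibration $\pi$, which has a section if $(F,L)=\Z$, see \cite[Chapters 2, 8 and 11]{Hu}.

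Suppose that $wg$ fixes $F$, with $w\in R$ and $g\in G$. Then $gF=w^{-1}F$ is a nef class in the $R$-orbit of $F$, so $gF=F$. Hence $\Gamma_X\cap N_F$ projects into the stabilizer $G_F$.

Translations preserve the $2$-form, so $MW(\pi)\subset G_F$. The group $G_F$ acts on the base of $\pi$ through a finite group, because $\pi$ has at least three singular fibers. The translations have finite index in the automorphism group of the generic fiber. Hence $MW(\pi)$ has finite index in $G_F$, and so $H_k(MW(\pi),\Q)=\bigwedge^kMW(\pi)\otimes\Q$ maps onto $H_k(G_F,\Q)$.
\end{proof}

\section{Special cycles}\label{scyc}
Here $V$ is again arbitrary. For $x\in V^k$ with $Q(x)>0$ let $\widetilde{\Hy}_x$ be the zero set of the map $\widetilde{\Hy}\ra\R^k$, $h\mapsto -((x_1,h),\dots,(x_k,h))$, co-oriented by this map. Put $\Hy_x=\widetilde{\Hy}_x\cap\Hy$. For a congruence subgroup $\Gamma$ the sum
\[ Z_\Gamma(x)=\sum_{x'\in\Gamma x}\Hy_{x'} \]
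is locally finite and defines a class in $H^k(\Gamma,\Q)$. It does not change if $x$ is replaced by $xD$ with $D\in GL_k(\Q)$ and $\det D>0$.

\begin{Thm}[{Bergeron-Li-Millson-Moeglin \cite[Theorem 8.11]{BLMM}}]\label{BLMM} If $3k<\rho-1$, then the classes $Z_\Gamma(x)$ span $H^k(\Gamma,\Q)$. \end{Thm}

This is stated in \cite{BLMM} for neat level. The general case follows by averaging over a finite quotient of $\Gamma$. The inequality holds under our standing assumption.

For a compact open subgroup $K\subset O(V_f)$ put $Y_K=O(V)\backslash(\widetilde{\Hy}\times O(V_f)/K)$. This is a finite union of quotients of $\Hy$ by congruence subgroups. We call the image of $\Hy\times\{1\}$ the \emph{main component}. Let
\[ \cH=\varinjlim_K H^k(Y_K,\C). \]
This is an admissible representation of $O(V_f)$. Since $2k<\rho-2$, every class has a unique square integrable harmonic representative \cite{MP}. Hence $\cH$ is unitary, and therefore semisimple.

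For a rational $T>0$ and $\phi\in\cS(V_f^k)$ let $Z(T,\phi)\in\cH$ be the class of the cycle whose part in $\widetilde{\Hy}\times\{g\}$ is
\[ \sum_{x\in V^k,\;Q(x)=T}\phi(g^{-1}x)\,\widetilde{\Hy}_x. \]
Then $gZ(T,\phi)=Z(T,g\phi)$. Let $\cH_0\subset \cH$ be the span of these classes.

\begin{Thm}[{Kudla-Millson \cite[Theorem 2]{KM}}]\label{KM} The series $\Theta(\phi)=\sum_{T>0}Z(T,\phi)q^T$ lies in $\cH\otimes\cM$. The map $\Theta:\cS(V_f^k)\ra\cH\otimes\cM$ commutes with $O(V_f)\times Mp_f$. \end{Thm}

Indeed, $\Theta(\phi)$ is the cohomology class of the theta function attached to $\phi$ and the Kudla-Millson form, and this gives the equivariance. The coefficients with singular $T$ involve the Euler form, which is zero in signature $(\rho-1,1)$.

\begin{Lem}\label{main} Let $\Gamma$ be a principal congruence subgroup of $SO(V)\cap O^+(V)$ of sufficiently divisible level. Then every cycle $Z_\Gamma(x)$ is the restriction to $\Hy\times\{1\}$ of some $Z(T,\phi)$. \end{Lem}
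\begin{proof} Let $K\subset SO(V_f)$ be the principal congruence subgroup defining $\Gamma$, and put $K^1=K\cap O'(V_f)$. If the level is divisible enough, then all local spinor norms of $K$ have even valuation. The spinor norm of an element of $\Gamma$ is moreover positive, so it is a square. Hence $\Gamma=K^1\cap O'(V)$.

Let $T=Q(x)$ and $\Omega=\{x'\in V_f^k: Q(x')=T\}$. By Witt's theorem the local factors of the orbit $K^1x$ are open in those of $\Omega$, and almost all of them consist of all integral points. So $K^1x$ is compact and open in $\Omega$. Choose $\phi$ whose restriction to $\Omega$ is the characteristic function of $K^1x$.

It remains to show that every rational $x'=\kappa x$ with $\kappa\in K^1$ lies in $\Gamma x$. The space $x^\perp$ is isotropic, so its isometries take all values of the determinant and the spinor norm. By Witt's theorem we can thus write $x'=\gamma x$ with $\gamma\in O'(V)$. Then $\gamma^{-1}\kappa\in O'(x^\perp_f)$. By strong approximation $\gamma^{-1}\kappa=\delta\kappa'$, with $\delta\in O'(x^\perp)$ and $\kappa'\in K^1$. Now $\gamma\delta=\kappa\kappa'^{-1}$ lies in $\Gamma$ and maps $x$ to $x'$.
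\end{proof}

Fix a cusp $F$. Restricting first to the main component and then to a lattice in $N_F$ gives a linear map $b:\cH\ra\Hom(\bigwedge^kV_0,\C)$. Define
\[ I:\cS(V_f^k)\ra\cS(V_{0,f}^k),\qquad (I\phi)(y)=\int_{\A_f^k}\phi(y_1+t_1F,\dots,y_k+t_kF)\,dt, \]
where $\Zh^k$ has volume one. This map is surjective.

\begin{Lem}\label{boundary} For $\lambda\in V_0^k$ we have $\sum_T b(Z(T,\phi))(\lambda_1\wedge\dots\wedge\lambda_k)\,q^T=\theta(I\phi,\lambda)$. \end{Lem}
\begin{proof} Both sides are multilinear in $\lambda$, so we may assume that the $E_{\lambda_j}$ lie in a congruence subgroup fixing $\phi$. Fix $T$. Take $h_0\in\Hy$ in the real span of $F$ and $F'$, with $(F,h_0)=-\epsilon$. The points $E_uh_0$ with $u\in V_0\otimes\R$ form a horosphere. The class $\lambda_1\wedge\dots\wedge\lambda_k$ is represented by a generic translate of the parallelepiped spanned by the $\lambda_j$ in this horosphere.

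The tuples $x$ with $Q(x)=T$ and $\phi(x)\neq0$ have bounded denominators. Consider the upper half space model with $F$ at infinity. A hyperplane $x_i^\perp$ with $(x_i,F)\neq0$ is a hemisphere whose radius is proportional to $(x_i,x_i)^{1/2}/|(x_i,F)|$, hence bounded. So for small $\epsilon$ only tuples with $x_i=y_i+t_iF$, $y\in V_0^k$, $t\in\Q^k$ contribute. For these
\[ -(x_i,E_uh_0)=\epsilon\,\bigl(t_i+(y_i,u)\bigr). \]
Fix $y$ and let $B$ be the matrix with entries $(y_i,\lambda_j)$. If $\det B=0$, then $\Hy_x$ misses the parallelepiped. Otherwise $\Hy_x$ meets it precisely when $t$ lies in a certain fundamental domain for $B\Z^k$, and then it does so once, with sign $\sgn\det B$. The function $t\mapsto\phi(y+tF)$ is periodic under $B\Z^k$. Its sum over $\Q^k/B\Z^k$ equals $|\det B|\,(I\phi)(y)$. So $y$ contributes $\det B\cdot(I\phi)(y)$.
\end{proof}

\section{Two results on theta series}\label{stheta}
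This section concerns only the definite space $V_0$, of dimension $r\geq 4k+3$. Put $s=r/2-k-1$. Then $s>k$, so that
\begin{equation}\label{zeta} \int_{GL_k(\A_f)\cap M_k(\Zh)}|\det a|^s\,da=\sum_{\Lambda\subset\Z^k}[\Z^k:\Lambda]^{-s}=\prod_p\prod_{i=0}^{k-1}(1-p^{i-s})^{-1}<\infty. \end{equation}
Here $\Lambda$ runs over the sublattices of finite index.

\begin{Not} Let $T>0$ be rational. By the Hasse-Minkowski theorem there is an $x\in V_0^k$ with $Q(x)=T$. Write $V_0=V_1\perp V_2$, where $V_1$ is spanned by the $x_i$. Let $\theta^*(\phi,x)$ be the average of $\theta(g\phi,x)$ over $g\in O(V_2)\backslash O(V_{2,f})$. It is a finite linear combination of such series.
\end{Not}

\begin{Lem}\label{unfold} Let $f\in\cM$ and $\phi\in\cS(V_{0,f}^k)$. For $g\in Mp_f$ put $\Psi(g)=c(gf,T)\,\overline{(\omega(g)\phi)(x)}$. Then
\[ \langle f,\theta^*(\phi,x)\rangle=C\int_{K'}\int_{GL_k(\A_f)}\Psi(m(a)u)\,|\det a|^{-k-1}\,da\,du, \]
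where $C>0$ does not depend on $f$ and $\phi$. The integral converges absolutely. \end{Lem}
\begin{proof} The function $\Psi$ descends to $Sp_{2k}(\A_f)$, and it is left invariant under the unipotent radical of $\cP$. By (\ref{hecke}) the integrand is $O(|\det a|^s)$. It vanishes unless $a$ lies in a fixed compact subset of $M_k(\A_f)$. So the convergence follows from (\ref{zeta}).

We may assume that $\phi=\phi_1\otimes\phi_2$, in accordance with $V_0=V_1\perp V_2$. Extend $\phi_1$ and $\phi_2$ to adelic Schwartz functions $\tilde\phi_1$ and $\tilde\phi_2$, using at infinity the functions $\det((y_i,x_j))e^{-2\pi\tr Q(y)}$ and $e^{-2\pi\tr Q(y)}$ respectively. Put $\tilde\phi=\tilde\phi_1\otimes\tilde\phi_2$.

We have $\dim V_2>2k+2$. In this range the Siegel-Weil formula \cite{We} states that the average of the theta functions of $\tilde\phi_2$ is the absolutely convergent series $\sum_{\gamma}(\omega(\gamma g)\tilde\phi_2)(0)$, summed over $\cP(\Q)\backslash Sp_{2k}(\Q)$. The theta function of $\tilde\phi_1$ is automorphic. Hence the automorphic form attached to $\theta^*(\phi,x)$ is
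\[ g\mapsto\sum_{\gamma\in\cP(\Q)\backslash Sp_{2k}(\Q)}\;\sum_{D\in GL_k(\Q)}(\omega(\gamma g)\tilde\phi)(xD). \]
Singular matrices $D$ do not appear. Indeed, the function at infinity is an eigenvector for the maximal compact subgroup and vanishes on linearly dependent tuples, so all of its translates vanish on them.

In the Petersson product we unfold the sum over $\gamma$. Integration over the unipotent radical of $\cP$ then pairs the term $D$ with the Fourier coefficient of $f$ of index $T[D]$. The sum over $D$ unfolds $GL_k(\Q)\backslash GL_k(\A)$ to $GL_k(\A)$. By the Iwasawa decomposition the result is the integral in the statement times an archimedean integral. Both forms have weight $\rho/2$, so the archimedean integral is a positive multiple of
\[ \int_{GL_k(\R)}|\det a|^{\rho-k-1}e^{-4\pi\tr T[a]}\,da, \]
which is finite and positive.
\end{proof}

\begin{Prop}\label{nonvan} If $f\in\cM$ is orthogonal to all $\theta(\phi,\lambda)$, then $f=0$. \end{Prop}
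\begin{proof} We show that $c(f,T)=0$, with $T$ and $x$ as above.

The map sending $\phi_2$ to the function $\Phi(g)=(\omega(g)\phi_2)(0)$ takes values in a representation induced from a character of the cover of $\cP(\A_f)$. We claim that it is onto. This can be checked at each prime $p$. The space $V_{2,p}$ has Witt index at least $k$. So $Q$ is a surjective submersion from the linearly independent tuples in $V_{2,p}^k$ to the symmetric matrices. The open Bruhat cell is parametrized by symmetric matrices, and on it $\Phi$ is, up to a constant, the Fourier transform of the push-forward of $\phi_2\,dy$ under $Q$. Hence we obtain all sections with compact support in the open cell. The translates of this cell cover the flag variety, and the claim follows.

Let $N$ be a positive integer, and let $\phi_1$ be the characteristic function of $x(1+NM_k(\Zh))$. Let $K''\subset K'$ be a small open subgroup fixing $f$ and $\phi_1$. By the claim we can choose $\phi_2$ such that $\Phi$ is right invariant under $K''$, is supported over $\cP(\A_f)K''$, and has $\Phi(1)=1$. For $\phi=\phi_1\otimes\phi_2$ the inner integral in Lemma~\ref{unfold} vanishes for $u$ outside this support, and is independent of $u$ inside it. We obtain
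\[ \int_{GL_k(\A_f)\cap(1+NM_k(\Zh))}c(m(a)f,T)\,\overline{\chi(m(a))}\,|\det a|^s\,da=0. \]
Let $K(N)$ be the principal congruence subgroup of $GL_k(\Zh)$ of level $N$. If $N$ is divisible enough, then the integrand equals $c(f,T)$ on $K(N)$. Estimate the rest of the integral by (\ref{hecke}) and divide by $\vol K(N)$. This gives
\[ |c(f,T)|\leq C_f(\det T)^{\rho/4}\Bigl(\prod_{p\nmid N}\prod_{i=0}^{k-1}(1-p^{i-s})^{-1}-1\Bigr). \]
Take $N=j!$ and let $j\ra\infty$. By (\ref{zeta}) the right hand side tends to zero.
\end{proof}

\begin{Prop}\label{basis} Let $W\subset V_0$ be an even lattice with discriminant form $A$. Suppose that $W\otimes\Z_p$ splits off $k$ unimodular hyperbolic planes for every $p$. Then the forms
\[ \bigl(\theta(g\phi^W_\mu,\lambda)\bigr)_{\mu\in A^k},\qquad g\in O(V_{0,f}),\ \lambda\in V_0^k, \]
span $S^{(k)}_{\rho/2}(A)$. \end{Prop}
\begin{proof} Let $f=(f_\mu)$ be orthogonal to all these forms, and write $c(T,\mu)=c(f_\mu,T)$. Call the pair $(T,\mu)$ \emph{compatible} if $T>0$ and $2(T-Q(y))$ is integral with even diagonal for the representatives $y$ of $\mu$. All other coefficients vanish. Call a $k$-tuple in a lattice \emph{primitive} if it is a basis of a direct summand.

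Fix a compatible pair, and choose $x\in V_0^k$ with $Q(x)=T$. Let $p$ be a prime. Let $u_i,v_i$ be standard bases of $k$ orthogonal hyperbolic planes in $W\otimes\Z_p$, and let $y$ be a representative of the $p$-part of $\mu$ orthogonal to these planes. Write $2(T-Q(y))=B+B^t$ with $B\in M_k(\Z_p)$. Then the vectors $y_i+u_i+\sum_jB_{ij}v_j$ form a primitive tuple in $W^\vee\otimes\Z_p$, in the class $\mu$, on which $Q$ takes the value $T$. For almost all $p$ the tuple $x$ itself has these properties. So by Witt's theorem there is a $g\in O(V_{0,f})$ such that $g^{-1}x$ is primitive in $W^\vee\otimes\Zh$ and lies in the class $\mu$.

Apply Lemma~\ref{unfold} to $f_\nu$ and $g\phi_\nu^W$, and sum over $\nu\in A^k$. The left hand side is zero. The sum of the functions $\Psi$ is right invariant under $K'$, since both families transform under the same unitary representation. By primitivity it vanishes at $m(a)$ unless $a\in M_k(\Zh)$. Modulo $GL_k(\Zh)$ such an $a$ is an integral matrix $D$ with $\det D>0$. By invariance under the rational points of $\cP$, the value at $m(D)$ is $c(T[D],\mu D)(\det D)^{-r-1}$; the exponent is the sum of the archimedean exponents $\rho/2$ and $r/2$. The finite adelic absolute value of $\det D$ is $(\det D)^{-1}$. Hence
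\begin{equation}\label{dirichlet} \sum_{D}c(T[D],\mu D)\,(\det D)^{k-r}=0, \end{equation}
where $D$ runs over the integral matrices of positive determinant modulo right multiplication by $SL_k(\Z)$.

Denote the term of (\ref{dirichlet}) with $D\Z^k=\Lambda$ by $a(\Lambda)$. By (\ref{hecke}) it is $O([\Z^k:\Lambda]^{-s})$. Each pair $(T[D],\mu D)$ is again compatible, so (\ref{dirichlet}) gives $\sum_{\Lambda'\subset\Lambda}a(\Lambda')=0$ for every $\Lambda$.

Let $\mathfrak{m}$ be the M\"obius function of the poset of sublattices of $\Z^k$. It is multiplicative. It equals $(-1)^jp^{j(j-1)/2}$ if $\Z^k/\Lambda\cong(\Z/p\Z)^j$, and it vanishes for the other quotients of $p$-power order. Therefore
\[ \sum_\Lambda|\mathfrak{m}(\Lambda)|\,[\Z^k:\Lambda]^{-s}=\prod_p\prod_{i=0}^{k-1}(1+p^{i-s})<\infty. \]
So the double sum $\sum_\Lambda\mathfrak{m}(\Lambda)\sum_{\Lambda'\subset\Lambda}a(\Lambda')$ converges absolutely. It is zero, and after interchanging the sums it equals $a(\Z^k)=c(T,\mu)$. Hence $f=0$.
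\end{proof}

\section{Homology classes from fibrations I}\label{sI}
This section contains the proofs of Theorems~\ref{thmcusp} and~\ref{thmspan}. We use two local results. Let $p$ be a prime.

\begin{Thm}[Howe duality \cite{Wa,GT}]\label{howe} Let $\alpha$ and $\beta$ be irreducible smooth representations of $O(V_p)$ and $Mp_{2k}(\Q_p)$. Then the space of equivariant maps $\cS(V_p^k)\ra\alpha\otimes\beta$ has dimension at most one. If it is non-zero, then each of $\alpha$ and $\beta$ determines the other. \end{Thm}

\begin{Thm}[{Rallis \cite[Appendix]{Ra}, see also \cite{SZ}}]\label{det} If $j<\dim V$, then every linear form on $\cS(V_p^j)$ that is invariant under $SO(V_p)$ is invariant under $O(V_p)$. \end{Thm}

Irreducible admissible representations of $O(V_f)$ and $Mp_f$ are restricted tensor products, and almost all factors have a unique spherical line. Hence Theorem~\ref{howe} also holds for $\cS(V_f^k)$.

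Fix a cusp $F$ and put
\[ \cK=\{c\in\cH_0 : b(gc)=0\mbox{ for all }g\in SO(V_f)\}. \]

\begin{Lem}\label{stable} The space $\cK$ is stable under $O(V_f)$. \end{Lem}
\begin{proof} It is stable under $SO(V_f)$. Every class has an open stabilizer, so it suffices to prove stability under each $O(V_p)$. As a representation of $SO(V_p)$, the space $\cH_0$ is a sum of irreducible unitary representations. Hence $\cH_0/\cK$ carries a positive definite Hermitian form invariant under $SO(V_p)$. Pull this form back to $\cH_0$. Its radical is $\cK$.

As a representation of $O(V_p)$, the space $\cH_0$ is a quotient of a direct sum of copies of $\cS(V_p^k)$. On each pair of copies the form gives a linear form on $\cS(V_p^{2k})$ that is invariant under $SO(V_p)$. Since $2k<\rho$, Theorem~\ref{det} shows that the Hermitian form is invariant under $O(V_p)$. So its radical is stable.
\end{proof}

\begin{Prop}\label{kzero} We have $\cK=0$. \end{Prop}
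\begin{proof} Decompose $\cH=\bigoplus\alpha\otimes M_\alpha$ and $\cM=\bigoplus\beta\otimes M_\beta$ into isotypic components. The multiplicity spaces are finite dimensional. By Theorems~\ref{KM} and~\ref{howe} we can write
\[ \Theta=\sum_{(\alpha,\beta)}t_{\alpha\beta}\otimes e_{\alpha\beta}, \]
with $t_{\alpha\beta}:\cS(V_f^k)\ra\alpha\otimes\beta$ surjective and $e_{\alpha\beta}\in M_\alpha\otimes M_\beta$. Each $\alpha$ and each $\beta$ occurs in at most one term. The space $\cH_0$ is the smallest subspace for which $\Theta$ takes values in $\cH_0\otimes\cM$. So its multiplicity space at $\alpha$ is the image of $e_{\alpha\beta}$, regarded as a map $M_\beta^*\ra M_\alpha$.

Suppose that $\cK\neq0$. By Lemma~\ref{stable} it contains an irreducible subrepresentation $\alpha\otimes v$, and $v=e_{\alpha\beta}(l)$ for some non-zero $l\in M_\beta^*$. The Petersson product induces an inner product on $M_\beta$. Let $w\in M_\beta$ represent $l$, and take a non-zero $f\in\beta\otimes w$. Since $\beta$ occurs in only one term of $\Theta$, we have
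\[ \langle\Theta(\phi),f\rangle\in\alpha\otimes v\subset\cK\qquad\mbox{for all }\phi. \]
Apply $b$. By Lemma~\ref{boundary} we get $\langle\theta(I\phi,\lambda),f\rangle=0$ for all $\phi$ and $\lambda$. Since $I$ is surjective, this contradicts Proposition~\ref{nonvan}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmcusp}] Here $\rho=n+1$. The rational homology of a subgroup of finite index maps onto that of $\Gamma$. So we may assume that $\Gamma$ is as in Lemma~\ref{main}. Let $c_0\in H^k(\Gamma,\C)$ restrict to zero on $\Gamma\cap N_F$ for every cusp $F$. We have to show that $c_0=0$.

By Theorem~\ref{BLMM} and Lemma~\ref{main} there is a $c\in\cH_0$ whose restriction to the main component is the restriction of $c_0$ to a subgroup of finite index. Fix a cusp $F$. For $\gamma\in O'(V)$ the element $b(\gamma c)$ is given by the restriction of $c_0$ to the cusp $\gamma^{-1}F$, so it is zero. By strong approximation $b(gc)=0$ for all $g\in O'(V_f)$.

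For $t\in\A_f^*$ let $d_t\in SO(V_f)$ be the identity on $V_0$, multiplication by $t$ on $F$, and multiplication by $t^{-1}$ on $F'$. Its spinor norm is $t$. So every element of $SO(V_f)$ has the form $d_tg$ with $g\in O'(V_f)$. We have $I(d_t\phi)=|t|^kI\phi$, so Lemma~\ref{boundary} gives $b\circ d_t=|t|^k\,b$ on $\cH_0$. Hence $c\in\cK$. By Proposition~\ref{kzero} we have $c=0$, and therefore $c_0=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmspan}] We have just shown that the groups $\Gamma_X\cap N_F$ span $H_k(\Gamma_X,\Q)$. Lemmas~\ref{same} and~\ref{cuspmw} give the statement for $G$. It follows for $\Aut(X)$ because $G$ has finite index. The last assertion follows because $G$ is finitely generated.
\end{proof}

\section{Homology classes from fibrations II}\label{sII}
We turn to Theorem~\ref{thmiso}. Let $V=L\otimes\Q$. For $\mu\in A^k$ let $Z(T,\mu)\in H^k(\Gamma_X,\Q)$ be the class of the sum of all $\Hy_x$ with $x\in\mu+L^k$ and $Q(x)=T$. This is the restriction of $Z(T,\phi^L_\mu)$ to the main component. For $z\in H_k(G,\C)=H_k(\Gamma_X,\C)$ define
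\[ \vartheta(z)_\mu=\sum_{T>0}\bigl(Z(T,\mu)\cdot z\bigr)\,q^T. \]
By Theorem~\ref{KM} we have $\vartheta(z)\in S^{(k)}_{\rho/2}(A)$. For $k=1$ the class of $g\in G$ is represented by a path from $h$ to $gh$, and this gives (\ref{walls}).

\begin{Ass}\label{ass} In the rest of this section $\rho\geq\ell+2k+3$. \end{Ass}

Write $U$ for the unimodular hyperbolic plane, and $\ell(M)$ for the minimal number of generators of the discriminant group of a lattice $M$.

\begin{Thm}[{Nikulin \cite[1.13.5, 1.14.2, 1.14.4]{Ni}}]\label{nik} Let $M$ be an indefinite even lattice with $\rank M\geq\ell(M)+3$. Then $M$ has an orthogonal summand $U$. It is determined by its signature and discriminant form, and every automorphism of the discriminant form is induced by an isometry of $M$. If $M$ is the orthogonal complement of a primitive sublattice $N$ of an even unimodular lattice, then any two primitive embeddings of $N$ into that lattice differ by an isometry of the latter. \end{Thm}

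\begin{Lem}\label{orbit} The primitive tuples $x$ in $L^\vee$ with given $Q(x)=T>0$ and given class $\mu\in A^k$ form at most one orbit under $\Gamma_X$. \end{Lem}
\begin{proof} Let $x$ and $x'$ be two such tuples, and let $M=x^\perp\cap L$. For each $p$ the form on $L/pL$ has rank at least $\rho-\ell$. So the form on $M/pM$ has rank at least $\rho-\ell-2k\geq3$. Hence Theorem~\ref{nik} applies to $M$.

Let $T_X$ be the transcendental lattice. Orthogonal projection identifies $H^2(X,\Z)/T_X$ with $L^\vee$. Choose $y_i\in T_X^\vee$ with $x_i+y_i\in H^2(X,\Z)$. Since $x_i'-x_i\in L$, we also have $x_i'+y_i\in H^2(X,\Z)$. The lattice $N$ spanned by $T_X$ and the $x_i+y_i$ is primitive, with orthogonal complement $M$. The identity on $T_X$, together with $x_i+y_i\mapsto x_i'+y_i$, defines a second primitive embedding of $N$.

By Theorem~\ref{nik} this embedding extends to an isometry of $H^2(X,\Z)$. Its restriction to $L$ acts trivially on $A$ and maps $x$ to $x'$. If it interchanges the sheets of $\widetilde{\Hy}$, then we precompose it with the isometry that is $-1$ on a summand $U$ of $M$ and $1$ on $U^\perp$.
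\end{proof}

\begin{Prop} The map $\vartheta$ is injective. \end{Prop}
\begin{proof} Suppose that $\vartheta(z)=0$. By Theorem~\ref{BLMM} it suffices to show that $Z_{\Gamma_X}(x)\cdot z=0$ for all $x$. After a change of basis of the span of $x$ we may take $x$ to be primitive in $L^\vee$. The numbers $\det Q(x)$ have bounded denominators, so we can use induction on $\det Q(x)$.

Let $T=Q(x)$ and let $\mu$ be the class of $x$. By Lemma~\ref{orbit} the cycle $Z(T,\mu)$ is the sum of $Z_{\Gamma_X}(x)$ and finitely many cycles $Z_{\Gamma_X}(x')$ with $x'$ not primitive. Each of the latter equals $Z_{\Gamma_X}(x'')$ with $x''$ primitive and $\det Q(x'')<\det T$, so it vanishes on $z$. Since $Z(T,\mu)\cdot z=0$, we obtain $Z_{\Gamma_X}(x)\cdot z=0$.
\end{proof}

\begin{Prop} The images under $\vartheta$ of the spaces $\bigwedge^kMW(\pi)\otimes\C$, with $\pi$ Jacobian, span $S^{(k)}_{\rho/2}(A)$. \end{Prop}
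\begin{proof} By Theorem~\ref{nik} we can write $L=U\perp W$. Put $V_0=W\otimes\Q$. For each $p$ the lattice $W\otimes\Z_p$ has an even unimodular summand of rank at least $\rho-2-\ell\geq 2k+1$. Such a summand splits off $k$ hyperbolic planes, so Proposition~\ref{basis} applies.

Let $g\in O(V_{0,f})$ and $W'=V_0\cap g(W\otimes\Zh)$. Then $g$ identifies the discriminant form of $W'$ with $A$, and $g\phi^W_\mu=\phi^{W'}_\mu$. By Theorem~\ref{nik} there is an isometry $U\perp W'\cong L$ inducing this identification. Take a cusp $F$ that is a primitive vector in this copy of $U$. At this cusp $I\phi_\mu^L=\phi_\mu^{W'}$, so Lemma~\ref{boundary} gives
\begin{equation}\label{atcusp} \vartheta(\lambda_1\wedge\dots\wedge\lambda_k)_\mu=\theta(\phi^{W'}_\mu,\lambda). \end{equation}
By Lemma~\ref{cuspmw} the class $\lambda_1\wedge\dots\wedge\lambda_k$ comes from a Jacobian fibration. By Proposition~\ref{basis} the forms (\ref{atcusp}) span $S^{(k)}_{\rho/2}(A)$.
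\end{proof}

The last two propositions prove Theorem~\ref{thmiso}.

Formula (\ref{transl}) is a special case of (\ref{atcusp}). Let $P'$ be the projection of $P$ to the orthogonal complement of the zero section and all fiber components. The map $P\mapsto P'$ is a homomorphism \cite{Sd}. For divisible enough $j$ the automorphism $t_P^j$ acts trivially on $F^\perp/\Z F$, so it lies in $N_F$. Evaluating it on the zero section shows that $t_P^j=E_{-jP'}$. So (\ref{atcusp}) gives (\ref{transl}) with $P'$ in place of $P$. The projection of $P$ to $W$ differs from $P'$ by a rational combination of roots of $W$. A root contributes zero to (\ref{transl}), because its reflection preserves all cosets of $W$ in $W^\vee$.

\section{The rank of the abelianization}\label{srank}
\begin{proof}[Proof of Corollary~\ref{corrank}] By Theorem~\ref{thmiso} the space $H_1(\Aut(X),\Q)$ is spanned by translations of Jacobian fibrations. Fiberwise inversion conjugates such a translation to its inverse. So this space is zero, and $\Aut(X)^{ab}$ is finite.

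The rank of $G^{ab}$ is $\dim S^{(1)}_{\rho/2}(A)$. Since $L$ has signature $\rho-2$, these forms take values in the odd part of $\C[A]$, which has dimension $d=(|A|-|A[2]|)/2$. Let $\mathsf{S}$ and $\mathsf{T}$ be the operators on the odd part given by the standard generators of $Mp_2(\Z)$. For an operator with eigenvalues $e^{2\pi i\beta_j}$, $0\leq\beta_j<1$, write $\Sigma$ for the sum of the $\beta_j$. The Riemann-Roch formula \cite[Section 7]{Bo} reads
\[ \dim S^{(1)}_{\rho/2}(A)=d+\frac{d\rho}{24}-\Sigma\bigl(e^{\pi i\rho/4}\mathsf{S}\bigr)-\Sigma\bigl((e^{\pi i\rho/6}\mathsf{ST})^{-1}\bigr)-\Sigma(\mathsf{T})-\dim\ker(\mathsf{T}-1). \]
The first two operators have order dividing $2$ and $3$ respectively.

The Gauss sums $g_j=\sum_{\mu\in A}e^{2\pi ijQ(\mu)}$ satisfy $|g_j|^2\leq|A|\,|A[j]|\leq j^8|A|$, because $\ell\leq 8$. The traces of $\mathsf{S}$ and $\mathsf{ST}$ have absolute value at most $|A|^{-1/2}\max_{1\leq j\leq3}|g_j|$, so they are bounded. Hence the first two sums are $d/4+O(1)$ and $d/3+O(1)$. By Weyl's criterion the values $Q(\mu)$ become equidistributed modulo one, so the last two terms together contribute $-d/2+o(d)$. The dimension is therefore $d(\rho-2)/24+o(d)$, as claimed.

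Now let $\rho=20$ and $|A|=p>3$. Then $d=(p-1)/2$. By Milgram's formula $g_1=i\sqrt p$. So $p\equiv3\bmod4$, and the $\beta_j$ for $\mathsf{T}$ are the numbers $a/p$ with $a$ a non-zero quadratic residue. Dirichlet's class number formula gives $\Sigma(\mathsf{T})=(p-1)/4-h(-p)/2$.

The two traces now have absolute value at most one. Since $d$ is odd, the first sum is $d/4\pm1/4$. The second is $d/3+e$ with $e\in\{0,\pm1/3\}$. The dimension is therefore
\[ \frac{3(p-1)}{8}+\frac{h(-p)}{2}\mp\frac14-e. \]
Since this is an integer, $e=0$.
\end{proof}

\begin{Rem} For $\rho=20$ and $|A|=3$ the space of cusp forms is spanned by $\eta^8E_6\,(e_\mu-e_{-\mu})$, where $\mu$ generates $A$. This gives the first entry of Table~\ref{tabrank}. So on this surface, studied by Vinberg \cite{Vi}, the series (\ref{walls}) of every symplectic automorphism is a multiple of this one form.

For the double plane branched along six general lines \cite{Kl} we have $\rho=16$ and $A\cong(\Z/2\Z)^6$. The odd part of $\C[A]$ is zero, so $G^{ab}$ is finite. The space $H_2(G,\C)\cong S^{(2)}_8(A)$ is spanned by the exterior squares of the Mordell-Weil groups of the fibrations in \cite[Theorem 1.1]{Kl}.
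\end{Rem}

\end{document}
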